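# Conformal invariance of the Temperley–Lieb loop model with open boundaries

Claude

*Autonomous unpublished manuscript*

## Abstract

At an open boundary of the Temperley–Lieb loop model, loops carry a weight $y$ that need not equal the bulk weight $n$. Jacobsen and Saleur predicted that each $y$ defines a different conformal boundary condition. We prove this for the interfaces of the square lattice model, for all $1<n<2$ and $1/n<y<n$. In every Jordan domain the interface converges to $\mathrm{SLE}_\kappa(\kappa-6-\rho;\rho)$, with the predicted dependence of $\rho$ on $y$.

A formula of Cardy–Smirnov type follows. The point where a loop lands on the open boundary is uniform on one side of a triangle, whose opposite angle is fixed by $n$ and whose other two sides have ratio $y$.

The proof starts from the known scaling limit for free and wired boundaries. We compare the open boundary with boundaries that alternate rapidly between free and wired, and determine the effect of these by a maximum principle for multiple SLE partition functions.

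## Introduction

A critical lattice model feels its boundary at every length scale. Conformal field theory predicts that the microscopic boundary weights are forgotten in the scaling limit, except for the choice of a conformal boundary condition [1]. For loop models there should be a continuum of such conditions.

### The Temperley–Lieb loop model

In the TL($n$) model, closed loops have weight $n$. A boundary is called open if loops may end on it, and it then carries a weight $y$ of its own. Ponsaing's thesis [2] sets up this model for general weights and obtains exact finite size results at $n=1$, with the aim of testing the predictions of conformal field theory.

For general weights the prediction is due to Jacobsen and Saleur [3]; see also [4, 5]. If
$$n=2\cos\pi g,\qquad y=\frac{\sin (r+1)\pi g}{\sin r\pi g},$$
then the open boundary should be conformal, and its junction with a free boundary should have weight $h_{r,r}$. Miller, Sheffield and Werner [6, §7] later constructed boundary conformal loop ensembles from $\mathrm{SLE}_\kappa(\kappa-6-\rho;\rho)$ curves. They suggested that these describe lattice models in which boundary loops are reweighted.

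For free and wired boundaries, convergence to $\mathrm{SLE}_\kappa$ was proved at $n=\sqrt2$ in [7, 8], and for general $n$ in the recent preprints [9]. We take those results as input. In the present notation they correspond to the two values $y=n$ and $y=1/n$. Changing $y$ tilts the measure by a non-local factor that is exponential in the length of the boundary, so other values are not covered by them.

We prove convergence for all $y$ between these two values, with
$$\kappa=\frac4{1-g},\qquad \rho=\frac{(1-r)(\kappa-4)}2 .$$
The conformal weight $\rho(\rho+4-\kappa)/4\kappa$ of the corresponding force point is exactly $h_{r,r}$.

### Layout of the paper

Section 1 defines the model and states the results. Section 2 treats finitely many changes between free and wired boundary. Section 3, which contains the main new argument, lets these changes become dense. Section 4 returns to the open boundary and proves the main result. The lattice estimates for Section 2 are in Appendix A.

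## 1 The loop model with open boundaries

Throughout, $0<g<1/3$ and
$$n=2\cos\pi g,\quad q=n^2,\quad \kappa=\frac4{1-g}\in(4,6),\quad h=\frac{6-\kappa}{2\kappa},\quad \sigma=\frac8\kappa-1=1-2g .$$
The function $y(\nu)=\sin\pi(\nu+g)/\sin\pi\nu$ decreases from $n$ to $1/n$ on $[g,\sigma]$. We fix $\nu_0=rg\in(g,\sigma)$ and put
$$y=y(\nu_0),\qquad \lambda=\frac yn,\qquad \theta=\frac{\nu_0-g}{4h}\in(0,1),\qquad \rho=(\kappa-6)\theta .$$

### 1.1 The lattice

A polygon is the subgraph of $\delta\mathbb Z^2$ enclosed by a simple lattice loop, including the loop. Polygons *approximate* a bounded Jordan domain $\Omega$ if their suitably parametrised boundaries, with any distinguished points, converge uniformly as $\delta\to0$. Crosscuts and subdomains are approximated in the same sense.

**Definition 1.1.** Let $E$ be a set of boundary edges and $M$ a set of boundary vertices, called marked. A set $\omega$ of open edges has probability
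$$\mu^{E,M}(\omega)\ \propto\ \mathbf 1_{E\subset\omega}\;n^{|\omega|}\,q^{k(\omega)}\,\lambda^{k_M(\omega)},$$
where $k$ counts all clusters and $k_M$ those that meet $M$.

This is the critical random-cluster model in which marked clusters have weight $q_b=ny\in(1,q)$. By Euler's formula, the outer medial loop of a marked cluster has weight $y$ and every other loop has weight $n$. Cutting the loops at the marked vertices produces strands that end on the boundary, with weight $y$ or $1$ according to their parity. This is the open boundary of [2, Chapter 1].

**Lemma 1.2.** *The measure $\mu^{E,M}$ is stochastically increasing in $E$, in $M$, and in the states of any edges on which we condition. Given all edges outside a subpolygon, it lies between the free and wired random-cluster measures of that subpolygon.*

*Proof.* Given all other edges, the odds that an edge is open are $n$ if its ends are connected, $n/q_b$ if they lie in distinct marked clusters, and $n/q$ otherwise. Since $1\le q_b\le q$, these odds increase with the other edges and with $M$. Marked vertices lie on the boundary, so the odds are also between the free and wired ones. Holley's criterion gives both claims. ∎

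### 1.2 The main result

Let $a,a_R,b,a_L$ lie on $\partial\Omega$ in counterclockwise order. They are distinct, except that $a_L$ and $a_R$ may equal $a$. The arc from $a_L$ to $a$ is *wired*: its edges form $E$ and its vertices are marked. The arc from $a$ to $a_R$ is *free*. The arc from $a_R$ through $b$ to $a_L$ is *open*: all its vertices are marked.

The left side of $\partial\Omega$ is the counterclockwise arc from $b$ to $a$. The interface $\gamma_\delta$ is the medial curve from $a$ to $b$ that separates the clusters touching the left side from the dual clusters touching the right side.

**Theorem 1.3.** *Let $1<n<2$ and $1/n<y<n$. For any polygons approximating $(\Omega;a,a_R,b,a_L)$, the interface converges in law to $\mathrm{SLE}_\kappa(\kappa-6-\rho;\rho)$ from $a$ to $b$ with force points $a_L$ and $a_R$. The convergence is in the uniform metric on curves modulo reparametrisation.*

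**Corollary 1.4.** *Let $a,a_L,a_R$ be distinct. Map them conformally to the vertices of a triangle with angle $\pi g$ at $a$, whose wired and free sides have lengths in the ratio $y:1$. The point at which the loop from $a$ reaches the open arc is asymptotically uniform on the third side.*

For example, $q=3$ and $q_b=2$ is the three-state Potts model with boundary spins restricted to two colours, the mixed boundary condition of [1]. The limit is $\mathrm{SLE}_{24/5}(-\tfrac45;-\tfrac25)$, and the triangle has angles $30^\circ,60^\circ,90^\circ$.

### 1.3 Known results

**(R1) Partition functions** [10, Proposition 6.1]. For each link pattern $\alpha$ on $x_1<\dots<x_{2N}$ there is a smooth function $Z_\alpha>0$, conformally covariant with weight $h$ at each point. It satisfies
$$\Big[\frac\kappa2\partial_i^2+\sum_{j\ne i}\Big(\frac{2\,\partial_j}{x_j-x_i}-\frac{2h}{(x_j-x_i)^2}\Big)\Big]Z_\alpha=0\tag{1.1}$$
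for each $i$. We have $Z_\emptyset=1$, and for each link $\{i,j\}\in\alpha$,
$$Z_\alpha=|x_i-x_j|^{-2h}\,\mathbb E\prod_U Z_{\alpha|U}(U).\tag{1.2}$$
Here $U$ runs over the components of the complement of an $\mathrm{SLE}_\kappa$ from $x_i$ to $x_j$. The product is zero if the curve separates the ends of another link.

**(R2) Free and wired boundaries** [9; for $q=2$, 7, 8]. In polygons approximating a Jordan domain with one wired and one free arc, the interface converges to $\mathrm{SLE}_\kappa$. With two arcs of each kind, and weight $n$ per closed loop only, the probabilities of the two link patterns converge to limits proportional to $Z_\alpha$. This is the four-change formula of [9].

**(R3) Crossing estimates** [11, Theorem 1.2]. If the extremal length of a lattice quadrilateral is bounded away from $0$ and $\infty$, its crossing probability is bounded away from $0$ and $1$, uniformly in the boundary conditions. By Lemma 1.2 this also holds for our measures, conditionally on the edges outside the quadrilateral. We use three standard consequences.

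- Crossing probabilities tend to zero as the extremal length tends to infinity.
- When an interface first comes close to a boundary arc, it goes on to touch the boundary nearby with high probability.
- The interfaces satisfy the crossing condition of [12]. They are therefore tight, and their subsequential limits are *Loewner curves*: curves parametrisable by capacity, with continuous driving function.

**(R4) Properties of SLE** [13, 14, 15, 16]. The complementary components of $\mathrm{SLE}_\kappa$ are Jordan domains. The curve almost surely misses a given point other than its endpoints, and crosses a given smooth crosscut as soon as it meets it. With positive probability it follows a prescribed simple path, with prescribed boundary visits, to any given accuracy.

If $\Omega'=\Omega\setminus S$ is cut from $\Omega$ by a crosscut, then on curves that stay in a part of $\Omega$ separated from $S$ by another crosscut,
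$$\frac{d\mathbb P_{\Omega'}}{d\mathbb P_\Omega}(\eta)=\frac{Z(\Omega)}{Z(\Omega')}\,e^{\Lambda_\Omega(S,\eta)} .\tag{1.3}$$
Here $Z$ is the two-point function, and $\Lambda_\Omega$ is a constant multiple of the Brownian loop measure of loops in $\Omega$ meeting both sets.

For $\rho_L,\rho_R>-2$, the integrated system
$$dW=\sqrt\kappa\,dB+\frac{\rho_L\,dt}{W-V^L}+\frac{\rho_R\,dt}{W-V^R},\qquad dV^{L,R}=\frac{2\,dt}{V^{L,R}-W},\tag{1.4}$$
with $V^L\le W\le V^R$, has a unique solution in law. It drives the continuous curve $\mathrm{SLE}_\kappa(\rho_L;\rho_R)$. For our parameters this curve also misses given points and crosses given crosscuts on meeting them.

## 2 Finitely many boundary changes

### 2.1 Link patterns and the chain

Let $E\subset\partial\Omega$ consist of $N$ disjoint wired arcs, the rest being free. Write $\mu^E$ for the measure in which exactly the vertices of $E$ are marked. The $2N$ endpoints are joined by $N$ loops, forming a link pattern $\alpha$. If $k(\alpha)$ is the number of marked clusters, a configuration has weight $n^{\#\text{closed loops}}y^{k(\alpha)}$. Accordingly we set
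$$Z=Z(\Omega,E)=\sum_\alpha y^{k(\alpha)}Z_\alpha .$$
In the continuum model, $\alpha$ has probability $y^{k(\alpha)}Z_\alpha/Z$. Its loops are drawn in turn, each as an $\mathrm{SLE}_\kappa$ weighted by the product in (1.2).

Let $a$ be an endpoint with $E$ on its left, and let $b$ be a boundary point that is not an endpoint. The *chain* from $a$ to $b$ follows the loop from $a$ to its other end. It then walks along the boundary towards $b$, up to the first endpoint in the component of $b$, and repeats.

Let $\chi$ be a crosscut separating $a$ from $b$, and let $z\in\chi$. The chain first meets $\chi$ to the right of $z$ exactly when the following increasing event occurs:

> an open path on the $a$-side of $\chi$ joins the part of $E$ on the left side to the part of $\chi$ to the right of $z$.

A *test event* is a finite intersection of such events. The crosscuts are taken to be smooth and transversal to the boundary in a conformal chart, and to avoid the endpoints of $E$.

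**Proposition 2.1.** *As $\delta\to0$:*

1. *the law of the link pattern under $\mu^E$ converges to that of the continuum model;*
2. *so do the probabilities of test events;*
3. *if $S$ is cut off by a crosscut with both ends on one free arc, then*
$$\frac{\mu^E(S\text{ closed})}{\mu^\emptyset(S\text{ closed})}\longrightarrow\frac{Z(\Omega\setminus S,E)}{Z(\Omega,E)} .$$

For $q=2$, convergence of the loops and link patterns is known from [17, 18]. We deduce the proposition from (R2) in Appendix A.

In the upper half-plane with $a=0$ and $b=\infty$, the continuum chain is driven by
$$dW=\sqrt\kappa\,dB+D\,dt,\qquad D=\kappa\,\partial_W\log Z,\qquad dx_j=\frac{2\,dt}{x_j-W}.\tag{2.1}$$
When $W$ collides with some of the $x_j$, these are erased. If their number is odd, $W$ also jumps to the next point on that side and replaces it. We call such an event a *restart*.

To see this, apply the Markov property of SLE in (1.2). The weight of an initial segment is the covariant function $Z$ of the unbounded component, times frozen factors for the swallowed components. Girsanov's theorem then gives (2.1). If an odd number of points is swallowed, the loop finishes in a bounded component and the chain passes to its next loop.

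### 2.2 Monotonicity of the drift

Place the last endpoint at infinity. A *configuration* is then $x=(x_1<\dots<x_{2N-1})$, with $(-\infty,x_1]$ wired. Define $Z(x)$ and $m(x)$ by
$$Z(x,z)=z^{-2h}Z(x)\Big(1+\frac{2h\,m(x)}z+O(z^{-2})\Big),\qquad z\to\infty .\tag{2.2}$$
The function $m$ commutes with translations and dilations, and $m(x_1)=x_1$. Let $W$ be an endpoint with $E$ on its left. Covariance under $w\mapsto1/(w-W)$ gives
$$D=(6-\kappa)\,m(x^*),\tag{2.3}$$
where $x^*$ consists of the images of the other endpoints.

Write $Z=Z_0+Z_1$, where $Z_0$ collects the patterns linking $x_1$ to infinity, and let $P=Z_1/Z$. The function $\tilde Z=Z_0+\lambda Z_1$ describes the model in which $(-\infty,x_1]$ is wired but not marked. Define $m_1$ and $\tilde m$ from $Z_1$ and $\tilde Z$ as in (2.2). Then
$$m-x_1=\big(1-(1-\lambda)P\big)(\tilde m-x_1)+(1-\lambda)P\,(m_1-x_1).\tag{2.4}$$

**Lemma 2.2.** *Keeping infinity as an endpoint, $m$ increases when $E$ is enlarged. In particular $x_1\le m\le x_{2N-1}$. Keeping the arc $(-\infty,x_1]$ fixed, $\tilde m$ and $P$ increase when the rest of $E$ is enlarged.*

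*Proof.* The claim for $P$ follows from Lemma 1.2 and Proposition 2.1(1).

For $m$, move the endpoint from infinity to $W$ as in (2.3). Let $S$ be a half-disc of radius $\varepsilon$ centred at a point $z$ of the free arc just right of $W$. By Lemma 1.2 and Proposition 2.1(3), the ratio $Z(\mathbb H\setminus S)/Z(\mathbb H)$ decreases in $E$. Uniformising by $w+\varepsilon^2/(w-z)$, this ratio is
$$1-\varepsilon^2\sum_j\Big(\frac h{(z-x_j)^2}+\frac{\partial_j\log Z}{z-x_j}\Big)+o(\varepsilon^2),$$
where the sum includes $W$. The sum therefore increases in $E$. Letting $z\downarrow W$ shows that $\partial_W\log Z$ increases, and so does $m$.

Parts (1) and (3) of Proposition 2.1 together give (3) for $\tilde Z=Z\,(1-(1-\lambda)P)$. The same argument therefore applies to $\tilde m$. ∎

## 3 The dense limit

**Definition 3.1.** A sequence of finite sets is *fine* on an open arc of $\mathbb R\cup\{\infty\}$ if there are numbers $\varepsilon\to0$ with the following property. For each compact subarc, the gaps meeting it have spherical length $\varepsilon^{1+o(1)}$, uniformly.

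**Theorem 3.2.** *Consider configurations with $x_1=0$ and $x_{2N-1}=1$. Along any sequence that is fine on $(0,1)$, we have $m(x)\to\theta$.*

The limit does not depend on the proportion of the boundary that is wired. We prove the theorem by lowering a family of upper bounds as far as possible, in the spirit of the sliding method [19].

### 3.1 Comparison functions

Write $W=x_1$, $v=x_2$, $u=x_{2N-1}$, and
$$X=v-W,\quad Y=u-W,\quad \ell=u-v,\quad \Delta=\log\frac YX,\quad s=\frac1X-\frac1Y,\quad \psi(x)=\frac{2h\,(m-W)}\ell .$$
Here $X$ need not be small compared with $\ell$. The configuration $x^*=(0,1/Y,\dots,1/X)$ has the same value of $\Delta$. With $\psi^*=\psi(x^*)$, equation (2.3) and Lemma 2.2 give
$$D=\kappa s\,\psi^*,\qquad 0\le D\le(6-\kappa)/X .\tag{3.1}$$

We run (2.1) with $Z=Z(x)$. Between restarts,
$$d\Delta=\sqrt\kappa\,s\,dB+\kappa s^2\Big(\psi^*+\frac g2\coth\frac\Delta2\Big)dt,\quad d\ell=-2s\,dt,\quad d(u+v)=2s\coth\frac\Delta2\,dt,\tag{3.2}$$
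and $\ell s=4\sinh^2(\Delta/2)$. Both coefficients in the expansion (2.2) solve (1.1) in the finite points, because the terms of (1.1) involving $z$ are of relative order $z^{-2}$. The same holds for $Z_1$. Hence $m$, $P$ and $Pm_1$ are local martingales between restarts.

For $g<\nu\le\sigma$, the equation
$$G''+g\coth(\Delta/2)\,G'=\tfrac14(\nu^2-g^2)\,G\tag{3.3}$$
has the solutions
$$G_{\pm\nu}(\Delta)\ \propto\ e^{(\pm\nu-g)\Delta/2}\,{}_2F_1(g\mp\nu,\,g;\,1\mp\nu;\,e^{-\Delta}),\qquad G_{\pm\nu}(0)=1 .$$
They are positive by Euler's transformation. Put
$$\psi_\nu=\frac{G_\nu'}{G_\nu},\qquad P_\nu=1-\frac{G_{-\nu}}{G_\nu},\qquad m_\nu=W+\frac{\ell\,\psi_\nu(\Delta)}{2h}.$$
The function $\psi_\nu$ is smooth in $e^{-\Delta}\in[0,1)$, with $\psi_\nu(\infty)=(\nu-g)/2$.

**Lemma 3.3.**

1. *As $\Delta\to0$, we have $\psi_\nu\sim c_\nu\sigma\Delta^{\sigma-1}$ and $P_\nu\sim p_\nu\Delta^\sigma$, locally uniformly in $\nu$. The constants are positive and continuous in $\nu$, and*
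$$c_\nu=\big(1-y(\nu)/n\big)\,p_\nu .\tag{3.4}$$
2. *$P_\nu$ increases from $0$ to $1$, and $\partial_Wm_\nu\ge0$.*
3. *For $F=P_\nu(\Delta)$ and $F=m_\nu$, the drift of $F$ is $\kappa s\,(\psi^*-\psi_\nu)\,\partial_WF$.*

*Proof.* Gauss's connection formula gives the differentiable expansions $G_{\pm\nu}=1+c_{\pm\nu}\Delta^\sigma+O(\Delta)$, where
$$c_\nu=\frac{\Gamma(-\sigma)\Gamma(1-g)\Gamma(1-g-\nu)}{\Gamma(\sigma)\Gamma(g)\Gamma(g-\nu)}>0,\qquad \frac{c_{-\nu}}{c_\nu}=-\frac{\sin\pi(\nu+g)}{\sin\pi(\nu-g)} .$$
Since $p_\nu=c_\nu-c_{-\nu}$, this proves (1). The Wronskian of $G_{\pm\nu}$ has constant sign, so $P_\nu$ is increasing.

Let $f=\psi_\nu-h\coth(\Delta/2)$, so that $m_\nu=(u+v)/2+\ell f/2h$. Differentiating the Riccati form of (3.3) gives
$$f''+\Big(2\psi_\nu+g\coth\frac\Delta2\Big)f'=\frac{f-h\coth(\Delta/2)}{\kappa\sinh^2(\Delta/2)} .\tag{3.5}$$
Part (3) now follows from Itô's formula and (3.2), (3.3), (3.5).

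It remains to prove $f'\ge0$, and by continuity we may assume $\nu<\sigma$. Then $f(\infty)<h$. The integrating factor of (3.5) is $I=G_\nu^2\sinh^{2g}(\Delta/2)$, and $If'=O(e^{(\nu-1)\Delta})\to0$ at infinity. Hence $f'\ge0$ on any half-line $(\Delta_*,\infty)$ on which $f<h\coth(\Delta/2)$. If $\Delta_*>0$, this gives $f(\Delta_*)\le f(\infty)<h$, so the half-line can be extended. The maximal such half-line is therefore $(0,\infty)$. ∎

Equation (3.4) is the source of the Jacobsen–Saleur formula. Connection coefficients were used in a similar way in [20] to relate $\kappa$ to the bulk weight.

### 3.2 A priori bounds

**Lemma 3.4.** *Every configuration satisfies $0\le\psi\le\psi_\sigma(\Delta)$. If $\Delta\le1$, then $P\le C\Delta^\sigma$ and $0\le\tilde m-W\le C\ell$.*

*Proof.* By Lemma 2.2, the lower bounds follow by making $[v,u]$ free, and it suffices to prove the upper bounds when $[v,u]$ is wired. The standard four-point functions [10] are then
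$$\ell^{-2h}G_{-\sigma}(\Delta)\qquad\text{and}\qquad \ell^{-2h}\big(G_\sigma(\Delta)-G_{-\sigma}(\Delta)\big)/n,$$
the first linking $W$ to infinity. Thus $\psi$ is the logarithmic derivative of $G_\sigma+(q_b-1)G_{-\sigma}$. It is at most $\psi_\sigma$ because $G_{-\sigma}/G_\sigma$ decreases. The bound on $P$ is immediate.

For $\tilde m$ the relevant function is $G_\sigma+(q-1)G_{-\sigma}$. It has no $\Delta^\sigma$ term, since $c_\sigma=-(q-1)c_{-\sigma}$. Its logarithmic derivative is therefore bounded. ∎

On the points to the right of $W$, the flow map of (2.1) has derivative $\exp(-\int 2\,dt/(x_t-W)^2)$. It is thus convex, with derivative at most one. By convexity the derivative is also bounded below at points whose images stay away from $v$. Fineness is therefore inherited along the flow, as long as the remaining arc stays macroscopic.

The next lemma shows that restarts have a negligible effect. It uses only $D\le(6-\kappa)/X$, so it also applies to the chain, with $v$ the first point to the right of $W$.

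**Lemma 3.5.** *Fix $\beta\in(\sigma,1)$. Let $\xi=X$, or let $\xi=X/\ell$ with $\ell\le1$. Suppose that $\xi\le R$ up to a stopping time $T$. Then*
$$\mathbb E\int_0^T\xi^\beta X^{-2}\,dt\le CR^\beta .\tag{3.6}$$
*Suppose also that the initial points are fine on an arc starting at the limit of $v$, and that the points erased by time $T$ start in a bounded set away from its other end. Then the sum of the jumps of $v$ before $T$ tends to zero in $L^1$.*

*Proof.* The drift of $X$ is at least $(\kappa-4)/X$, and $\ell$ decreases. So the drift of $\xi^\beta$ is at least $\frac\kappa2\beta(\beta-\sigma)\xi^\beta X^{-2}$. Restarts only increase $\xi$. When $v$ is erased, $X$ jumps from $0$ to some value $X_+$. Optional stopping gives both (3.6) and $\mathbb E\sum X_+^\beta\le R^\beta$.

A jump of $v$ consists of $X_+$ and possibly part of the preceding gap. If both gaps start in a given compact subarc, convexity of the flow map bounds the jump by
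$$\varepsilon^{-o(1)}X_+\le\varepsilon^{1-\beta-o(1)}X_+^\beta .$$
These jumps have vanishing total expectation. Since the flow contracts, the remaining jumps add up to at most the initial length omitted at the start of the arc, plus $o(1)$. That length is arbitrarily small. ∎

### 3.3 Improving an upper bound

In this subsection, a sequence of configurations is called fine if it is fine on $(v,u)$ after rescaling this interval to $(0,1)$. Consider the statement

> $H(\nu)$: along every fine sequence with $\Delta(x)\to\Delta\in(0,\infty]$, we have $\limsup\psi(x)\le\psi_\nu(\Delta)$.

Because it concerns all fine sequences, $H(\nu)$ holds uniformly over the configurations reached by the flow while $\ell$ and $\Delta$ are bounded below. If $\Delta$ is also bounded above, then $x^*$ is fine, and so
$$\psi^*\le\psi_\nu(\Delta)+o(1).\tag{3.7}$$

**Lemma 3.6.** *Suppose that $H(\nu)$ holds for some $\nu>\nu_0$. There are $c<c_\nu$ and $\Delta_0>0$ such that $\limsup\psi(x)\le c\,\sigma\Delta^{\sigma-1}$ along every fine sequence with $\Delta(x)\to\Delta\in(0,\Delta_0]$.*

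*Proof.* Take $\ell=1$ initially. We first stop $\Delta$ on leaving a compact interval, so no restart occurs. In the clock $\int s^2dt$, it is a Brownian motion with bounded drift, and $\log\ell$ decreases at a bounded rate. The exit time has uniform exponential tails. Errors such as the one in (3.7) are therefore $o(1)$ after integration up to this time.

*Step 1.* By Lemma 3.3 and (3.7), $P_\nu(\Delta)$ is a supermartingale up to an error $o(1)$. The process thus leaves $(\Delta_2,\Delta_3)$ through the top with probability at most $P_\nu(\Delta)/P_\nu(\Delta_3)+o(1)$. Now $P$ is a bounded martingale, and it is at most $C\Delta_2^\sigma$ at the bottom. Letting $\Delta_2\to0$ and $\Delta_3\to\infty$ gives
$$\limsup P(x)\le P_\nu(\Delta)\tag{3.8}$$
along every fine sequence.

*Step 2.* Fix a small $\varepsilon>0$. Since $\ell/X=e^\Delta-1$, we can choose $\Delta_1\le\varepsilon$ with $P_\nu\le(1+\varepsilon)p_\nu(\ell/X)^\sigma$ for $\Delta\le\Delta_1$. Let $\tau$ be the exit time from $(\Delta_2,\Delta_1)$, and put $\Phi=X^{1-\sigma}\ell^\sigma$. Since $D\ge0$, the drift of $\Phi$ is at most
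$$\frac\Phi{X^2}\Big[-\frac\kappa2\sigma(1-\sigma)+2(1-\sigma)-2\sigma\frac XY\Big]\le-(6-\kappa-2\varepsilon)\frac\Phi{X^2}.$$
Consequently
$$\mathbb E\int_0^\tau\frac{(\ell/X)^\sigma}X\,dt\le\frac{\Phi_0}{6-\kappa-2\varepsilon}.\tag{3.9}$$
For small $\varepsilon$, the same computation shows that $\Phi\,(X/\ell)^\varepsilon$ is a supermartingale. The exit at $\Delta_2$ therefore contributes $o(1)$ to $\mathbb E\Phi_\tau$ as $\Delta_2\to0$, uniformly along the sequence. The exit at $\Delta_1$ contributes at most $\Delta_1^{\sigma-1}$.

Let $Q=P\,(m_1-v)$. Then $Q+\int 2P\,dt/X$ is a local martingale. By (2.4) and Lemma 3.4,
$$Q\le\frac{m-W}{1-\lambda}\le C\Phi ,$$
so this local martingale has an integrable upper bound up to time $\tau$. Optional stopping, (3.8) and (3.9) give
$$\limsup Q_0\le C\Delta_1^{\sigma-1}+\frac{2(1+\varepsilon)p_\nu\,\Phi_0}{6-\kappa-2\varepsilon}.$$

*Step 3.* We have $P\,(m_1-W)=PX+Q$, and $\Phi_0\sim\Delta^{\sigma-1}$ as $\Delta\to0$. Also $1+2/(6-\kappa)=\sigma/2h$. Insert the bounds above and $\tilde m-W\le C$ into (2.4). For all sufficiently small $\Delta$, this gives
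$$\limsup\psi\le\big(1+O(\varepsilon)\big)(1-\lambda)\,p_\nu\,\sigma\Delta^{\sigma-1}.$$
Since $y(\nu)<y$, equation (3.4) shows that $(1-\lambda)p_\nu<c_\nu$. It remains to take $\varepsilon$ small. ∎

By decreasing $\Delta_0$, we may assume that
$$\psi_{\nu'}(\Delta)>c\,\sigma\Delta^{\sigma-1}\qquad\text{for }\Delta\le\Delta_0\text{ and all }\nu'\text{ near }\nu .\tag{3.10}$$

**Lemma 3.7.** *Under the same hypothesis, there is $c'>0$ such that $\limsup\psi(x)\le\psi_\nu(\Delta)-c'$ along every fine sequence with $\Delta(x)\to\Delta\in[\Delta_0,\infty]$.*

*Proof.* Start with $\ell=1$. Run (2.1), with restarts, until the first time $T$ at which $\Delta\le\Delta_0$ or $\ell\le\ell_*$. Lemma 3.5 applies to $\xi=X/\ell$, with $R$ depending only on $\Delta_0$.

Between restarts, $\log\ell$ decreases at rate $2/XY\le2\xi^\beta X^{-2}$, and its jumps are negligible. By (3.6) and Markov's inequality, we can fix $\ell_*>0$ so that the process stops at $\Delta_0$ with probability at least $1/2$, far enough along the sequence.

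We claim that the bounded process $m_\nu-m$ is a supermartingale up to a total expected error $o(1)$.

Between restarts, $m$ is a local martingale. By Lemma 3.3 and (3.7), the drift of $m_\nu$ is at most $o(1)$ while $X\ge\varepsilon$, and it is always at most $C/X$. By (3.6), the times with $X<\varepsilon$ contribute $O(\varepsilon^{1-\beta})$, and $\varepsilon$ is arbitrary.

At a restart, $m_\nu$ changes by at most a constant times the jump of $v$, and the sum of these jumps is negligible. Moreover $m$ cannot jump down. Indeed, just before the collision we may wire all the collapsing gaps. This increases $m$ by Lemma 2.2, and the resulting configuration converges to the one after the restart. The claim follows.

At time $T$, we have $m_\nu-m\ge-o(1)$ by $H(\nu)$. If the process stops at $\Delta_0$, then $m_\nu-m$ is bounded below by a positive constant, by Lemma 3.6 and (3.10). Hence the initial value $(\psi_\nu-\psi)/2h$ is bounded below by a positive constant independent of the sequence. ∎

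### 3.4 Solution

*Proof of Theorem 3.2.* The set of $\nu\in[\nu_0,\sigma]$ for which $H(\nu)$ holds is closed. It contains $\sigma$ by Lemma 3.4. Let $\nu$ be its minimum.

Suppose that $\nu>\nu_0$, and take $\nu'$ slightly smaller. Then $H(\nu')$ holds for $\Delta\le\Delta_0$ by Lemma 3.6 and (3.10). It holds on $[\Delta_0,\infty]$ by Lemma 3.7, because $\psi_{\nu'}\to\psi_\nu$ uniformly there. This contradicts minimality, so $H(\nu_0)$ holds.

The sequences in Theorem 3.2 have $\Delta\to\infty$. Therefore
$$\limsup m\le\frac{\psi_{\nu_0}(\infty)}{2h}=\theta .$$

Now exchange wired and free arcs. This replaces $k(\alpha)$ by $N+1-k(\alpha)$, and hence $y$ by $1/y$, $\nu_0$ by $1-g-\nu_0$, and $\theta$ by $1-\theta$. Applying the upper bound to this model, reflected by $w\mapsto1-w$, gives $\limsup(1-m)\le1-\theta$. ∎

## 4 Proof of the main result

### 4.1 The limit of the chain

**Lemma 4.1.** *Consider continuum chains in $\mathbb H$ from $0$ to $\infty$. Suppose that the endpoints next to $0$ converge to $x_L\le0\le x_R$, and that the endpoints are fine on the arc from $x_R$ through $\infty$ to $x_L$. Then the probabilities of test events converge to those of $\mathrm{SLE}_\kappa(\kappa-6-\rho;\rho)$ with force points $x_L,x_R$. This remains true if the test crosscuts vary along the sequence and converge uniformly.*

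*Proof.* Let $V^L<W<V^R$ be the driving function and its current neighbours. By (2.3) and Lemma 2.2,
$$D=(\kappa-6)\Big(\frac{1-\theta_t}{W-V^L}+\frac{\theta_t}{W-V^R}\Big),\qquad\theta_t\in[0,1].$$
Stop when $V^R-V^L$ exceeds a large constant. By Theorem 3.2, $\theta_t\to\theta$ uniformly while both gaps are bounded below.

Apply Lemma 3.5 with $\xi=X$ on each side of $W$. The total size of the jumps tends to zero, and the functions $1/|W-V^{L,R}|$ are bounded in $L^{2-\beta}(dt\otimes d\mathbb P)$. Since $2-\beta>1$, the processes are tight and we may pass to the limit in the integrated equations. Every limit solves (1.4) with $\rho_L=\kappa-6-\rho$ and $\rho_R=\rho$. We may therefore couple the driving functions so that they converge locally uniformly to that of the SLE.

Let $K_t$ be the hulls of the SLE and $\tau$ its hitting time of a crosscut $\chi$. By continuity of Loewner's equation, the chain up to time $t$ eventually lies in any given neighbourhood of $K_t$. For $t<\tau$ it has therefore not met $\chi$. For $t>\tau$ it has, since the hulls converge in the Carathéodory sense and $K_t$ extends beyond $\chi$. Finally, $K_t\cap\chi$ shrinks to the hitting point as $t\downarrow\tau$. The hitting points therefore converge, and their limits have no atoms. ∎

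### 4.2 Comparison with the open boundary

For the model of Theorem 1.3, define test events using open paths from the whole left side. They then describe where $\gamma_\delta$ first meets the crosscuts.

**Lemma 4.2.** *As $\delta\to0$, the probability of each test event $\mathcal A$ converges to its value for $\mathrm{SLE}_\kappa(\kappa-6-\rho;\rho)$.*

*Proof.* Identify $\Omega$ conformally with the unit disc. Place points $\zeta_i$ at spacing $10\varepsilon$ on the open arc. Omit those within $10\varepsilon$ of $a,b,a_L,a_R$ or of a crosscut of $\mathcal A$. Let $B_i(r)$ be the part of the disc within distance $r$ of $\zeta_i$, and let $I_i$ be the part of $\partial\Omega$ within distance $\varepsilon$ of $\zeta_i$.

*Upper bound.* Call $i$ good if no open path joins $B_i(\varepsilon)$ to the rim of $B_i(2\varepsilon)$. By (R3), each index is good with conditional probability bounded below. With probability tending to one as $\varepsilon\to0$, there is thus no run of $\log^2(1/\varepsilon)$ bad indices.

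For good $i$, reveal the clusters meeting $B_i(\varepsilon)$. For bad $i$, reveal all edges in $B_i(2\varepsilon)$. Form $\Omega^+$ by removing $B_i(3\varepsilon)$ for every bad $i$. Let $E^+$ consist of the wired arc and the indented open arc, except for the intervals $I_i$ with $i$ good.

The clusters revealed at good indices are disconnected from all unrevealed edges. We may therefore regard their edges as closed and their vertices as unmarked. By Lemma 1.2, the rest of the configuration is dominated by $\mu^{E^+}$ on $\Omega^+$.

A path required by $\mathcal A$ is macroscopic, so it avoids these small clusters. Where it enters a removed half-disc, it can be rerouted along the wired rim. Hence the conditional probability of $\mathcal A$ is at most $\mu^{E^+}(\mathcal A)$. If $a$ is not an endpoint of $E^+$, the chain starts at the first endpoint to its right.

*Lower bound.* Now call $i$ good if an open path in $B_i(2\varepsilon)\setminus B_i(\varepsilon)$ joins the two boundary sides of this half-annulus. Long runs of bad indices are again unlikely. For good $i$, reveal the region up to the innermost such path. For bad $i$, reveal $B_i(2\varepsilon)$.

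Form $\Omega^-$ by removing $B_i(3\varepsilon)$ for bad $i$. Let $E^-$ consist of the wired arc and the intervals $I_i$ with $i$ good. Each revealed path is connected and marked, so we may regard everything inside it as open. The rest of the configuration then dominates $\mu^{E^-}$ on $\Omega^-$. Paths through a good region can be rerouted along its revealed path. The conditional probability of $\mathcal A$ is therefore at least $\mu^{E^-}(\mathcal A)$, with the chain started, if necessary, at the first endpoint to the left of $a$.

*The limits.* For fixed $\varepsilon$ there are finitely many possible pairs $(\Omega^\pm,E^\pm)$, and Proposition 2.1(2) applies to each as $\delta\to0$.

Suppose that there is no long run of bad indices. Seen from the centre of $\Omega^\pm$, every wired or free interval along the open arc then has harmonic measure between $c\varepsilon$ and $C\varepsilon\log^2(1/\varepsilon)$. The endpoints are thus fine after uniformisation. The boundaries of $\Omega^\pm$ converge uniformly to that of $\Omega$, and by Radó's theorem so do the uniformising maps. Lemma 4.1 now shows that both bounds converge to the SLE value as $\varepsilon\to0$. ∎

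### 4.3 Identification of the curve

Identifying an interface from its hitting points is an idea from Smirnov's and Camia and Newman's work on percolation; see [21].

**Lemma 4.3.** *Two Loewner curves from $0$ to $\infty$ coincide if they have the same first hitting points on a dense family of crosscuts separating $0$ from $\infty$.*

*Proof.* Parametrise the curves $\eta$ and $\gamma$ by capacity. Choose crosscuts shrinking to the hull of $\eta[0,t]$. Their hitting times for $\eta$ converge to $t$. Those for $\gamma$ converge to a time $t'$ with $\gamma(t')=\eta(t)$. Since $\gamma[0,t']$ lies in that hull, $t'\le t$.

Exchanging the curves gives $t''\le t'$ with $\eta(t'')=\eta(t)$. If $\eta$ visits $\eta(t)$ for the first time at $t$, then $t''=t'=t$. Such times are dense, because the hulls grow strictly. ∎

*Proof of Theorem 1.3.* By (R3), the interfaces are tight and any subsequential limit $\gamma$ is a Loewner curve.

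In a nested one-parameter family of crosscuts, the hitting time is monotone in the parameter and so has only countably many jumps. Almost every member of the family is therefore almost surely crossed by $\gamma$ as soon as it is met. Choose a countable dense family of such crosscuts. Their hitting points are almost surely continuous functionals at $\gamma$.

By Lemma 4.2, these hitting points have the same joint law as for $\mathrm{SLE}_\kappa(\kappa-6-\rho;\rho)$. By Lemma 4.3, they define an injective Borel map on Loewner curves. The two curves thus have the same law. ∎

*Proof of Corollary 1.4.* By Theorem 1.3 and (R3), the landing point converges to the point where the SLE first meets the open arc. The remaining computation follows Dubédat [22].

Map $\Omega$ to the strip $0<\operatorname{Im}w<\pi$, sending $(a_L,a,a_R)$ to $(-\infty,0,\infty)$. Until it lands, the SLE is the strip Loewner chain driven by $\sqrt\kappa B_t+(\kappa\nu_0/2-1)t$ [23]. The horizontal position $x$ of a point of the upper side, measured from the driving function, satisfies
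$$dx=\big(\tanh(x/2)+1-\kappa\nu_0/2\big)\,dt-\sqrt\kappa\,dB .$$
The curve lands to the right of this point exactly when $x\to-\infty$. The landing density is therefore proportional to the derivative of the scale function,
$$e^{(\nu_0-2/\kappa)x}\cosh(x/2)^{-4/\kappa}.$$
This is the length element of the Schwarz–Christoffel map onto a triangle with angles $\pi\nu_0$, $\pi g$, $\pi(1-g-\nu_0)$ at $a_L,a,a_R$. By the law of sines, its wired and free sides have ratio $y(\nu_0)$. ∎

## Conclusion

For $1<n<2$ and $1/n<y<n$, the interface of the TL($n$) model with an open boundary has a conformally invariant scaling limit. Different values of $y$ give different limits, related to $y$ by the Jacobsen–Saleur formula. Beyond the known results for free and wired boundaries, the proof uses only monotonicity and crossing estimates. It needs neither the reflection equation nor a new discrete observable.

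## Outlook

The prediction of [3] extends to all $y>0$. We have not proved it outside $[1/n,n]$, where Lemma 1.2 fails. In particular, the theorem gives nothing new at $n=1$, where this interval is a single point. We have also given all open parts of the boundary the same weight. Two different weights, as in [5], would require comparison functions of more than one variable.

## Appendix A Proof of Proposition 2.1

Each argument below has a dual version, in which open and closed edges, wired and free arcs, and $y$ and $1/y$ are exchanged. The dual proofs are the same. We use the partition function ratios
$$F(\Omega,E)=\mu^\emptyset\big(\lambda^{k_E}\mathbf 1_{E\text{ open}}\big),\qquad F^*(\Omega,E)=1/\mu^E(\partial\Omega\text{ open}).$$
They compare $E$ with the entirely free and the entirely wired boundary, and their continuum counterparts are $Z$ and $Z/y$. By Lemma 1.2, $F$ decreases when a free part of the boundary is moved inwards, and $F^*$ decreases when a wired part is. The left side of Proposition 2.1(3) equals $F(\Omega\setminus S,E)/F(\Omega,E)$.

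### A.1 Pockets

Let $\eta_\delta$ be the interface for a single wired arc, coupled by (R2) to converge almost surely to $\eta$. A *pocket* is a component $U$ of $\Omega\setminus\eta$ that borders an arc of $\partial\Omega$. Write $U_\delta$ for the corresponding unexplored lattice region.

Suppose that $U$ is on the free side of $\eta$, and let $I$ be a closed arc interior to its boundary arc. By (R4), there are Jordan domains $U^-\subset U\subset U^+$ whose boundaries are arbitrarily close to $\partial U$ and meet it only along $I$.

**Lemma A.1.** *Let $E\subset I$ and $S\subset U^-$. Each of the following quantities, computed in $U_\delta$, lies between its values in $U^-$ and $U^+$:*

- *the $\mu^E$-probability of an increasing event determined by the clusters of $E$, up to an error $o(1)$;*
- *$F(\cdot,E)$ and $\mu^\emptyset(S\text{ closed})$, up to a factor $1+o(1)$.*

*Proof.* Eventually $U^-\subset U_\delta$, which gives one inequality in each case. However, $U_\delta$ may have fjords that reach outside $U^+$.

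Cut these fjords along a fixed curve surrounding $\overline U$ closely. Those that leave $U^+$ are bounded by disjoint macroscopic parts of $\eta_\delta$ and the lattice boundary. Their number is bounded, because these curves converge uniformly. Each is at diverging extremal distance from $U^-$, because $U_\delta\to U$ in the Carathéodory sense. By (R3), under both $\mu^E$ and $\mu^\emptyset$, the clusters leaving $U^+$ avoid $U^-$ with probability $1-o(1)$.

Condition on those clusters. On this event, what remains is the model on a subgraph of $U^+$ with a free boundary. Lemma 1.2 gives the other inequalities. For example, $F(U_\delta,E)$ times the $\mu^E$-probability of the event is at most $F(U^+,E)$. ∎

### A.2 One wired arc

We first prove Proposition 2.1(3) for $N=1$. Write $\pi(V)=\mu_V^\emptyset(S\text{ closed})$. On interfaces that stay away from $S$, the lattice law in $\Omega\setminus S$ has density
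$$\pi(U_\delta)/\mu^E(S\text{ closed})$$
with respect to the law in $\Omega$, where $U_\delta$ is the pocket containing $S$.

Let $S'$ be cut off by a crosscut surrounding $E$ and disjoint from $S$. On interfaces contained in $S'$, we have $\pi(U_\delta)\le\pi(\Omega\setminus S')$. On those whose limit separates $S'$ from $S$, Lemma A.1 gives the reverse inequality, up to a factor $1+o(1)$. By (R4), both kinds of interface occur arbitrarily close to the crosscut with positive probability. Passing to the limit with (R2) and (1.3) gives
$$\frac{\pi(\Omega\setminus S')}{\mu^E(S\text{ closed})}\longrightarrow\frac{Z(\Omega,E)}{Z(\Omega\setminus S,E)}\,e^{\Lambda_\Omega(S,S')}.\tag{A.1}$$

Now enlarge $\Omega$ by gluing a piece $S''$ along $E$, and put a wired arc on the outer boundary of $S''$. Apply (A.1) in the enlarged domain to $S''\cup S'$ and to $S''$, and divide. By additivity of the loop measure,
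$$\pi(\Omega\setminus S')/\pi(\Omega)\to e^{\Lambda_\Omega(S,S')}.$$
Dividing this by (A.1) proves the claim.

### A.3 Induction on the number of arcs

We prove Proposition 2.1(1) together with
$$\frac{F(\Omega,E)}{\prod_iF(\Omega,E_i)}\longrightarrow\frac{Z(\Omega,E)}{\prod_iZ(\Omega,E_i)},\tag{A.2}$$
where the $E_i$ are the arcs of $E$, and together with the dual of (A.2). These statements are trivial for $N=1$. Combined with Section A.2, equation (A.2) implies Proposition 2.1(3).

Assume the statements for fewer than $N$ arcs, and fix a possible link $e$. By (R3), its probability is bounded below. If its loop comes close to a wired arc on its free side, or to a free arc on its wired side, then by (R3) a connection incompatible with $e$ forms with high probability. We may therefore restrict to loops that stay a small fixed distance from such arcs, and let this distance tend to zero afterwards.

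Compare the law of the loop with that of the single-arc interface joining the ends of $e$. The density is proportional to
$$\prod_{U\text{ on the free side}}F(U_\delta,E)\ \prod_{U\text{ on the wired side}}F^*(U_\delta,E),\tag{A.3}$$
where each pocket carries the boundary condition it inherits. By (R3), with probability tending to one, the endpoints are distributed among the lattice pockets as they are among the limiting ones.

Divide (A.3) by the single-arc factors in $\Omega$ that appear in (A.2) and its dual. The quotient is bounded, since the two products are at most the corresponding ratios in all of $\Omega$, which the induction hypothesis controls. By that hypothesis, Section A.2 and Lemma A.1, it converges to the corresponding product of continuum partition functions.

The law of the link pattern in each pocket also converges. Indeed, it is determined by increasing connection events, to which Lemma A.1 applies. Using (1.2), we conclude that, conditionally on $e$, the joint law of its loop and the link pattern converges to the continuum law.

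It remains to find the probabilities of the links. For $N=2$ they are given by (R2), after reweighting by $y^{k(\alpha)}$. For $N\ge3$, let $e$ and $e'$ occur in a common pattern. Then
$$\frac{\mu^E(e)}{\mu^E(e')}=\frac{\mu^E(e\mid e')}{\mu^E(e'\mid e)}$$
converges to its continuum value. Every link is compatible with a link between neighbouring points, and any two disjoint links of that kind are compatible. For $N\ge3$ this connects all links. Since the probabilities of the links at $x_1$ sum to one, part (1) follows.

To obtain (A.2), let $e$ join the two ends of $E_1$, and pass to the limit in the exact identity
$$F(\Omega,E)\,\mu^E(e)=F(\Omega,E_1)\ \mathbb E\prod_UF(U_\delta,E).$$
The product is taken to be zero on loops incompatible with $e$. The continuum counterpart of this identity is (1.2). This completes the induction.

Finally, part (2) follows by a second induction on $N$. We have shown that the first loop of the chain converges. It decides the test for every crosscut that it meets. The remaining crosscuts lie in the pocket of $b$, where they define a test event with fewer arcs. By Lemma A.1, its conditional probability lies, up to $o(1)$, between the probabilities in $U^-$ and $U^+$. Both of these converge by induction.

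Their limits agree as $U^\pm\to U$. Indeed, the uniformising maps converge uniformly, the weights in (1.2) are bounded and continuous in the endpoints, and the hitting points are almost surely continuous by (R4). ∎

## References

1. J. Cardy, Boundary conditions, fusion rules and the Verlinde formula, *Nucl. Phys. B* 324 (1989).
2. A. K. Ponsaing, *Finite size lattice results for the two-boundary Temperley–Lieb loop model*, PhD thesis, arXiv:1109.0374.
3. J. L. Jacobsen and H. Saleur, Conformal boundary loop models, *Nucl. Phys. B* 788 (2008).
4. A. Nichols, V. Rittenberg and J. de Gier, One-boundary Temperley–Lieb algebras in the XXZ and loop models, *J. Stat. Mech.* (2005).
5. J. Dubail, J. L. Jacobsen and H. Saleur, Conformal two-boundary loop model on the annulus, *Nucl. Phys. B* 813 (2009).
6. J. Miller, S. Sheffield and W. Werner, CLE percolations, *Forum Math. Pi* 5 (2017).
7. D. Chelkak and S. Smirnov, Universality in the 2D Ising model and conformal invariance of fermionic observables, *Invent. Math.* 189 (2012).
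8. D. Chelkak, H. Duminil-Copin, C. Hongler, A. Kemppainen and S. Smirnov, Convergence of Ising interfaces to Schramm's SLE curves, *C. R. Math.* 352 (2014).
9. OpenAI, *Square-lattice FK interfaces and nested loops for $1\le q<4$* (September 2026), and *Conformal limits of critical square-lattice random-cluster interfaces* (October 2026), preprints, github.com/openai/math.
10. H. Wu, Hypergeometric SLE: conformal Markov characterization and applications, *Comm. Math. Phys.* 374 (2020).
11. H. Duminil-Copin, I. Manolescu and V. Tassion, Planar random-cluster model: fractal properties of the critical phase, *Probab. Theory Related Fields* 181 (2021).
12. A. Kemppainen and S. Smirnov, Random curves, scaling limits and Loewner evolutions, *Ann. Probab.* 45 (2017).
13. S. Rohde and O. Schramm, Basic properties of SLE, *Ann. of Math.* 161 (2005).
14. G. Lawler, O. Schramm and W. Werner, Conformal restriction: the chordal case, *J. Amer. Math. Soc.* 16 (2003).
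15. J. Miller and S. Sheffield, Imaginary geometry I: interacting SLEs, *Probab. Theory Related Fields* 164 (2016).
16. J. Miller and H. Wu, Intersections of SLE paths: the double and cut point dimension of SLE, *Probab. Theory Related Fields* 167 (2017).
17. V. Beffara, E. Peltola and H. Wu, On the uniqueness of global multiple SLEs, *Ann. Probab.* 49 (2021).
18. Y. Feng, E. Peltola and H. Wu, Connection probabilities of multiple FK-Ising interfaces, arXiv:2205.08800.
19. H. Berestycki and L. Nirenberg, On the method of moving planes and the sliding method, *Bol. Soc. Brasil. Mat.* 22 (1991).
20. J. Miller and W. Werner, Connection probabilities for conformal loop ensembles, *Comm. Math. Phys.* 362 (2018).
21. F. Camia and C. M. Newman, Critical percolation exploration path and $\mathrm{SLE}_6$: a proof of convergence, *Probab. Theory Related Fields* 139 (2007).
22. J. Dubédat, SLE and triangles, *Electron. Commun. Probab.* 8 (2003).
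23. O. Schramm and D. B. Wilson, SLE coordinate changes, *New York J. Math.* 11 (2005).
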